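\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ve}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{The Calabi-Yau equation with arbitrary volume form for torus invariant almost complex structures on four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Donaldson's conjectured estimates for the Calabi-Yau equation on a compact symplectic four-manifold whenever the almost complex structure is preserved by a two-torus. No symmetry of the volume form is assumed. In particular, the equation is solvable for every normalized volume form on the Kodaira-Thurston manifold.
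\end{abstract}

\section{Introduction}

Let $(M,\Omega)$ be a compact connected symplectic four-manifold and let $J$ be an almost complex structure tamed by $\Omega$. Given a smooth volume form $\sigma$ with $\int_M\sigma=\int_M\Omega^2$, we study the Calabi-Yau equation
\begin{equation}\label{eq:cy}
\omega^2=\sigma,\qquad d\omega=0,\qquad [\omega]=[\Omega],\qquad \omega \text{ compatible with } J.
\end{equation}

For K\"ahler manifolds this equation was solved by Yau \cite{Y}, and Cao \cite{Cao} gave a proof by a parabolic flow. Gill \cite{Gi} extended the flow method to the complex Monge-Amp\`ere equation on Hermitian manifolds, and Chu \cite{Chu} to almost Hermitian manifolds. The forms produced by these last two flows are in general not closed.

When $J$ is not integrable, \eqref{eq:cy} is an elliptic system. Donaldson \cite{D} conjectured that its solutions satisfy $C^\infty$ \textit{a priori} estimates in terms of $(J,\Omega,\sigma)$; see \cite[Conjecture 1.1]{TWY}. Weinkove \cite{W} treated the case of small Nijenhuis tensor. Tosatti, Weinkove and Yau \cite{TWY} reduced the conjecture to an integral bound and proved it under a positive curvature condition. One of Donaldson's motivations, the existence of some compatible symplectic form, has recently been established in \cite{OA}. That statement does not prescribe the volume form.

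The standard test case for the conjecture is the Kodaira-Thurston manifold $\Gamma\backslash(\mathrm{Nil}^3\times\mathbb{R})$. Tosatti and Weinkove \cite{TW2} solved \eqref{eq:cy} there when $\sigma$ is invariant under a two-torus, and other torus bundles were treated under the same assumption in \cite{FLSV,BFV1}. Buzano, Fino and Vezzoni \cite{BFV2} weakened the assumption to invariance of $\sigma$ under a circle; see also \cite{TW3,V}. In all of these papers the symmetry of $\sigma$ reduces \eqref{eq:cy} to an equation in two or three variables, and general volume forms are left open.

Our main result allows every volume form.

\begin{theorem}\label{main}
Fix an effective smooth action of the torus $T^2$ on $M$. Let $\mathcal{K}$ be a set of triples $(J,\Omega,\sigma)$ as above, compact in the $C^\infty$ topology, in which every $J$ is $T^2$-invariant. Then for each $k$ there is a constant $C_k$ such that $\|\omega\|_{C^k}\le C_k$ for every solution of \eqref{eq:cy} with data in $\mathcal{K}$.
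\end{theorem}

\begin{corollary}\label{cor}
Let $\Omega$ be compatible with $J$. Suppose that either
\begin{enumerate}
\item[(a)] $(M,\Omega,J)$ is the Kodaira-Thurston manifold with a left invariant almost K\"ahler structure, or
\item[(b)] $b^+(M)=1$ and $J$ is invariant under an effective action of $T^2$.
\end{enumerate}
Then \eqref{eq:cy} has a unique smooth solution for every smooth volume form $\sigma$ with $\int_M\sigma=\int_M\Omega^2$.
\end{corollary}

Part (b) includes all toric almost K\"ahler four-manifolds. We do not prove Donaldson's conjecture for general $J$. However, the first half of our argument needs no symmetry, and gives the following estimate. A constant is called \emph{uniform} if it can be chosen the same for all data in a given $C^\infty$ compact set. We write $d^cf=-df\circ J$.

\begin{theorem}\label{holder}
For arbitrary data $(J,\Omega,\sigma)$ there are uniform constants $C,\delta>0$ such that every solution of \eqref{eq:cy} can be written as
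$$\omega=\Omega+dd^cu+db,\qquad \|u\|_{C^\delta}+\|b\|_{C^\delta}\le C,$$
for a smooth function $u$ and a smooth one-form $b$. Moreover, $\int_{B_r}\omega\wedge\Omega\le Cr^{2+\delta}$ for every ball $B_r$ of radius $r$.
\end{theorem}

The proof shares some features with the method of \cite{Gi}. There, the logarithm of the trace of the unknown metric is played off against a normalized potential. The conclusion then comes from a Li-Yau estimate \cite{LY} for the logarithmic gradient of positive solutions of the heat equation of that metric. We use the same heat equation, but before the metric is under control. The pointwise Li-Yau estimate is then unavailable, and an integrated version takes its place.

Section 2 fixes notation and recalls the results we need from \cite{TWY}. In Section 3 we construct $u$ and $b$. The form $b$ is a singular integral of $u$, and a cancellation coming from the type of the Nijenhuis tensor shows that it is bounded. In Section 4 we use an integral form of the second order estimate to prove Theorem \ref{holder}.

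In Section 5 we suppose that a sequence of solutions blows up, and start the heat equation where the metrics are large. This produces weights that are asymptotically harmonic. Green's functions of the unknown metric are used in the K\"ahler case in \cite{GPS}. We also need an inequality of Serre \cite{Se1,Se2}.

The torus enters in Section 6. An infinitesimal form of Donaldson's uniqueness argument \cite{D} shows that the metrics can only degenerate along complexified orbits of its one-parameter subgroups. In Section 7 we rule this out, using the Liouville theorem as in Garnett's theory of harmonic measures \cite{Ga} and a length-area argument in the manner of Ahlfors.

\section{Preliminary estimates}

Let $\omega_g$ be the $(1,1)$ part of $\Omega$, and let $g$ and $g'$ be the metrics of $\omega_g$ and $\omega$. Norms and inner products without a subscript refer to $g'$. Functions are integrated over $M$ against $\sigma$ unless we indicate otherwise, and $C$ denotes a uniform constant. For a two-form $\gamma$ put
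$$\tr'\gamma=\frac{2\gamma\wedge\omega}{\omega^2},\qquad \tr_g\gamma=\frac{2\gamma\wedge\omega_g}{\omega_g^2},\qquad \tau=\tr'\Omega .$$
Thus $\tr'\gamma=\sum_i\gamma(e_i,Je_i)$ in a $g'$-unitary frame. For functions $f_1,f_2$ and one-forms $\alpha,\beta$,
$$\tr'(df_1\wedge d^cf_2)=\langle df_1,df_2\rangle,\qquad |\tr'(\alpha\wedge\beta)|\le|\alpha||\beta|,\qquad \int\tr' d\alpha=0 .$$
Hence $\triangle'=\tr' dd^c$ is the Laplace-Beltrami operator of $g'$. The product of the two eigenvalues of $\omega$ with respect to $\omega_g$ is prescribed. So $\tr_g\omega$ is comparable to $\tau$, and
\begin{equation}\label{eq:basic}
\tau\ge C^{-1},\qquad \tau^{-1}g\le g'\le C\tau g,\qquad |\tr'\gamma|\le C\tau|\gamma|_g,\qquad \int\tau=2\int_M\Omega^2.
\end{equation}
In particular $|\alpha|\le\sqrt\tau|\alpha|_g$ and $|\alpha|_g\le C\sqrt\tau|\alpha|$.

We use two results of Tosatti, Weinkove and Yau.

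\begin{theorem}[\cite{TWY}]\label{twy}
Let $\omega$ solve \eqref{eq:cy}.
\begin{enumerate}
\item[(a)] If $\gamma$ is a two-form with positive $(1,1)$ part, then $\triangle'\log\tr'\gamma\ge-A\tau$, where $A>0$ depends only on bounds for the data and for $\gamma$.
\item[(b)] A uniform upper bound for $\tau$ implies uniform $C^k$ bounds for $\omega$ for all $k$.
\end{enumerate}
\end{theorem}

The proof of \cite[Theorem 3.1]{TWY} gives $\triangle'\log\tr_{\hat g}g'\ge-C\tr_{g'}\hat g-C$ for any almost Hermitian metric $\hat g$. This is (a), since in dimension four $\tr_{\hat g}g'/\tr_{g'}\hat g$ is the prescribed ratio of the volume forms. Part (b) is stated in this form in \cite[Theorem 3.3]{TW1}.

Around each point $x$ we use coordinates $z=(z_1,z_2)$, $|z|<3r_0$, obtained from a fixed finite atlas by affine maps, in which $g$ and $J$ are standard at the origin. Here $r_0$ is small and uniform. Let $J_0$ be the standard complex structure and $d^c_0$ its operator. Put $B_r=\{|z|<r\}$ and $\eta=dd_0^c\log|z|^2$. The next lemma is a weighted form of Lelong's mass bound (compare \cite[Section 5]{TW1}).

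\begin{lemma}\label{lem:mass}
For $r\le r_0$ and every smooth $f\ge0$,
\begin{equation}\label{eq:mass}
\frac1{r^2}\int_{B_r}f\tau\le C\int f\tau+C\Big(\log\frac1r\int|df|^2\Big)^{1/2}.
\end{equation}
Moreover $\int_{B_{2r_0}}|\tr'\eta|\le C$.
\end{lemma}

\begin{proof}
Let $\rho=(|z|^2+r^2)^{1/2}$. On $J_0$-complex lines, $dd_0^c\log\rho^2$ and $dd_0^c\rho$ are bounded below by $C^{-1}r^2\rho^{-4}$ and $C^{-1}\rho^{-1}$. Their Euclidean norms are at most $C\rho^{-2}$ and $C\rho^{-1}$. Since $|J-J_0|_g\le C|z|$, for a large uniform $K$ the function $\psi=\log\rho^2+K\rho$ satisfies
$$\tr' dd_0^c\psi\ge C^{-1}(r^2\rho^{-4}+\rho^{-1})\tau .$$
Multiply by $f$ and by a cutoff equal to one on $B_{2r_0}$, and integrate by parts. This gives
\begin{equation}\label{eq:psi}
\int_{B_{2r_0}}f\tr' dd_0^c\psi\le C\int f\tau+C\Big(\int|df|^2\Big)^{1/2}\Big(\int_{B_{3r_0}}\rho^{-2}\tau\Big)^{1/2}.
\end{equation}
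Taking $f=1$ shows that $\int_{B_r}\tau\le Cr^2$. Summing over dyadic annuli gives $\int_{B_{3r_0}}\rho^{-2}\tau\le C\log(1/r)$, and \eqref{eq:mass} follows. Finally $|\tr' dd_0^c\log\rho^2|\le C\tr' dd_0^c\psi$. The last claim follows from \eqref{eq:psi} with $f=1$ and Fatou's lemma as $r\to0$.
\end{proof}

Let $d$ be the distance of $g$, and define
$$I_k(x)=\int d(x,\cdot)^{-k}\tau,\qquad k=1,2,3.$$
The bound $\int_{B_r}\tau\le Cr^2$ gives $I_1\le C$. By the composition rule for Riesz kernels,
\begin{equation}\label{eq:riesz}
\int d(x,\cdot)^{-2}I_3+\int d(x,\cdot)^{-3}I_2\le CI_1(x)\le C .
\end{equation}
Splitting into dyadic annuli also shows that, for $0\le\delta<1$,
\begin{equation}\label{eq:morrey}
\int_{B_r}\tau\le Cr^{2+\delta}\text{ for all balls}\quad\Longrightarrow\quad\int_{B_r}I_3\le C'r^{3+\delta}\text{ for all balls}.
\end{equation}

\section{The potential}

In this section we find a substitute for the $\partial\bar\partial$-lemma. We use the standard fact that a classical pseudodifferential operator of order $-k$ on $M$, for $k=1,2,3$, has a kernel bounded by $Cd^{k-4}$.

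\begin{theorem}\label{thm:pot}
There are a smooth function $u$ and a smooth one-form $b$ with $\omega=\Omega+dd^cu+db$ and
$$u\le C,\qquad |b|_g\le C,\qquad |u|+|du|_g+|\nabla^g b|_g\le CI_3 .$$
\end{theorem}

\begin{proof}
The operator $\tr_gdd^c$ is elliptic of index zero. By the maximum principle its kernel consists of the constants, and its image contains no nonzero constant. So there are a unique function $u$ with $\int u=0$ and a unique constant $\kappa$ such that
$$\tr_gdd^cu+\kappa=\tr_g\omega .$$
Pairing with the kernel of the adjoint gives $|\kappa|\le C$. The map $\tr_g\omega\mapsto u$ has order $-2$. Its kernel is a negative multiple of $d^{-2}$ plus $O(d^{-1})$, and so is bounded above. Therefore
$$u\le C,\qquad |u|\le CI_2\le CI_3,\qquad |du|_g\le CI_3 .$$

Let $\gamma=\omega-\Omega-dd^cu$, let $\mathcal{G}$ be the Green operator of the Hodge Laplacian of $g$, and put $b=\mathcal{G}d^*\gamma$. Since $\gamma$ is exact, $db=\gamma$ and $d^*\gamma=2d^*\gamma^+$, where $\gamma^+$ is the self-dual part for $g$. Writing a superscript $a$ for the $J$-anti-invariant part,
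$$\gamma^+=\tfrac12(\kappa-2)\omega_g-\Omega^a-(dd^cu)^a .$$
Thus $b=Tu+b_0$, where $b_0$ is uniformly bounded in $C^\infty$ and $Tu=-2\mathcal{G}d^*(dd^cu)^a$. For vector fields $\bar V,\bar W$ of type $(0,1)$ we have
\begin{equation}\label{eq:nij}
dd^cu(\bar V,\bar W)=2\sqrt{-1}\,\partial u([\bar V,\bar W]).
\end{equation}
Hence $T$ has order zero, the map $\tr_g\omega\mapsto\nabla^gTu$ has order $-1$, and $|\nabla^gb|_g\le CI_3$.

It remains to bound $Tu$ at a point $x$. By \eqref{eq:nij}, the $(0,2)$ part of $dd^cu$ at $x$ involves only the derivatives $\partial_{z_k}u$. On $(0,2)$-forms, the principal part of $d^*$ at $x$ also involves only the derivatives $\partial_{z_i}$. So the principal symbol of $T$ at $x$ is a bounded linear combination of those of $\partial_{z_i}\partial_{z_k}\Delta_0^{-1}$ and their conjugates, where $\Delta_0$ is the Euclidean Laplacian. No mixed derivatives occur.

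Let $v=\chi u$, where $\chi$ is a cutoff supported in $B_{2r_0}$ and equal to one on $B_{r_0}$. Freezing the principal symbol at $x$ gives
\begin{equation}\label{eq:freeze}
|Tu(x)|_g\le C\sum_{i,k}\Big|\,\mathrm{p.v.}\!\int v\,\frac{\bar z_i\bar z_k}{|z|^6}\,dV_0\Big|+C\int d(x,\cdot)^{-3}|u|,
\end{equation}
where $dV_0$ is Euclidean volume. The last term is bounded by \eqref{eq:riesz}.

Put $\zeta=\bar z_i\bar z_k/|z|^2$. Away from the origin, $\eta$ is closed and its kernel is the radial complex line. On such a line $\zeta$ is a multiple of $e^{-2\sqrt{-1}\vartheta}$, where $\vartheta$ is the polar angle. It follows that
$$dd_0^c\zeta\wedge\eta=-16\,\frac{\bar z_i\bar z_k}{|z|^6}\,dV_0,$$
and that $d_0^c\zeta\wedge\eta$ restricts to zero on the spheres $|z|=\ve$. By Green's formula on $\{|z|>\ve\}$, the principal value in \eqref{eq:freeze} is $-1/16$ times
\begin{equation}\label{eq:green}
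\int\zeta\,dd_0^cv\wedge\eta=\int\zeta\,dd^cv\wedge\eta-\int d\zeta\wedge(d_0^cv-d^cv)\wedge\eta .
\end{equation}
Now $|\zeta|\le1$, $|d\zeta|_g\le C|z|^{-1}$, $|\eta|_g\le C|z|^{-2}$ and $|d_0^cv-d^cv|_g\le C|z|I_3$. Also $|dd^cv-\chi\omega|_g\le CI_3$, because $dd^cu=\omega-\Omega-db$. Hence \eqref{eq:green} is bounded in absolute value by
$$C\int_{B_{2r_0}}|\tr'\eta|+C\int d(x,\cdot)^{-2}I_3 .$$
Lemma \ref{lem:mass} and \eqref{eq:riesz} complete the proof.
\end{proof}

Taking the trace of the decomposition gives
\begin{equation}\label{eq:lapu}
\triangle'u=2-\tau-\tr' db .
\end{equation}
We have no uniform pointwise bound for $db$. However, with a uniform $B\ge\sup|b|_g$, every smooth $f$ satisfies
\begin{equation}\label{eq:db}
\Big|\int f\tr' db\Big|=\Big|\int\tr'(df\wedge b)\Big|\le B\int\sqrt\tau\,|df| .
\end{equation}

\section{The H\"older estimate}

We now consider the usual quantity from the second order estimate. Because of the term $\tr' db$, we integrate by parts instead of applying the maximum principle.

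\begin{proof}[Proof of Theorem \ref{holder}]
Let $A$ be given by Theorem \ref{twy} for $\gamma=\Omega$, and set $Q=\frac1{2A}\log\tau-u$. By \eqref{eq:lapu},
$$\triangle'Q\ge\tfrac12\tau-2+\tr' db .$$
Multiply by $e^{\ve Q}$, where $\ve B^2\le\frac12$, and use \eqref{eq:db}. Since $\ve B\sqrt\tau|dQ|\le\frac\ve2|dQ|^2+\frac14\tau$, we obtain
\begin{equation}\label{eq:Q}
\int e^{\ve Q}\Big(\frac\ve2|dQ|^2+\frac14\tau\Big)\le2\int e^{\ve Q}\le2\Big(\int\tau^{\ve/A}\Big)^{1/2}\Big(\int e^{-2\ve u}\Big)^{1/2}.
\end{equation}
By Theorem \ref{thm:pot} and \eqref{eq:morrey} with $\delta=0$, we have $\int_{B_r}(|u|+|du|_g)\le Cr^3$. The John-Nirenberg inequality \cite[Theorem 7.21]{GT} shows that the right side of \eqref{eq:Q} is bounded for a small uniform $\ve$, which we now fix.

The function $f=e^{\ve Q/2}$ satisfies $\int(|df|^2+f\tau)\le C$. Since $u\le C$, we also have $f\ge C^{-1}\tau^{s}$ with $s=\ve/(4A)$. So \eqref{eq:mass} gives
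$$\int_{B_r}\tau^{1+s}\le Cr^2\sqrt{\log(1/r)} .$$
By H\"older's inequality, $\int_{B_r}\tau\le Cr^{2+\delta}$ with $\delta=s/(1+s)$. Then \eqref{eq:morrey} gives
$$\int_{B_r}(|du|_g+|\nabla^gb|_g)\le Cr^{3+\delta},$$
and Morrey's lemma \cite[Theorem 7.19]{GT} yields the $C^\delta$ bounds.
\end{proof}

A consequence is a Hardy inequality for the unknown metric.

\begin{lemma}\label{lem:hardy}
For every smooth $f$ we have $\displaystyle\int f^2(\tau+|du|^2)\le C\int(|df|^2+f^2)$.
\end{lemma}

\begin{proof}
Multiply \eqref{eq:lapu} by $f^2e^{-\ve u}$, with $\ve$ as above, and use \eqref{eq:db}. This gives
$$\int e^{-\ve u}f^2(\tau+\ve|du|^2)\le\int e^{-\ve u}\Big(2f^2+2|f||df|(|du|+B\sqrt\tau)+\ve Bf^2\sqrt\tau|du|\Big).$$
The last term contributes at most half of the left side. The lemma follows from Young's inequality and the bound $|u|\le C$.
\end{proof}

\section{The heat equation}

Suppose that Theorem \ref{main} fails. By Theorem \ref{twy}(b), there is a sequence of solutions with
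$$\Lambda=\sup_M\tau\to\infty .$$
Put $L=\log\Lambda$. We suppress the index of the sequence and pass to subsequences freely. We may assume that the data converge smoothly and, by Theorem \ref{holder}, that $u$ and $b$ converge uniformly. Limits carry the subscript $\infty$. The symmetry of $J$ is not used in this section.

We first show that $\tau$ is large in an integral sense. Multiplying $\triangle'\log\tau\ge-A\tau$ by $\tau^p$ gives $p\int\tau^p|d\log\tau|^2\le A\int\tau^{p+1}$. By the Sobolev embedding $W^{1,1}\subset L^{4/3}$ for $g$, for $p\ge1$,
$$\|\tau^p\|_{L^{4/3}}\le C\int\big(p\tau^{p+1/2}|d\log\tau|+\tau^p\big)\le Cp\int\tau^{p+1}\le Cp\Lambda\int\tau^p .$$
Iterate with $p=8(4/3)^j$, $j\ge0$. The reciprocals of these exponents sum to $1/2$, so $\Lambda\le C\Lambda^{1/2}\|\tau\|_{L^8}$. That is,
\begin{equation}\label{eq:L8}
\int\tau^8\ge C^{-1}\Lambda^4 .
\end{equation}

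Let $H_t$ solve the heat equation of $g'$,
$$\frac{\partial H}{\partial t}=\triangle'H,\qquad H_0=\frac{\tau^8}{\int\tau^8},$$
and define $G=\int_0^\infty e^{-t}H_t\,dt$. Then $G-\triangle'G=H_0$ and $\int G=1$. By \eqref{eq:L8} and the maximum principle, $C^{-1}\Lambda^{-8}\le G\le C\Lambda^4$. For every Lipschitz function $f$,
\begin{equation}\label{eq:harm}
\Big|\int\langle dG,df\rangle\Big|=\Big|\int f(H_0-G)\Big|\le\osc f .
\end{equation}
Taking for $f$ a truncation of $\log G$ gives our substitute for the Li-Yau estimate:
\begin{equation}\label{eq:ly}
\int_{\{a\le\log G\le a'\}}G|d\log G|^2\le a'-a,\qquad\text{and so}\qquad\int G|d\log G|^2\le CL .
\end{equation}

\begin{lemma}\label{lem:G}
We have $C^{-1}L\le\int G\tau\le CL$.
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{eq:ly} and Lemma \ref{lem:hardy} with $f=\sqrt G$. Jensen's inequality then gives $\int G\log\tau\le\log(CL)$. On the other hand, by \eqref{eq:L8},
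$$8\int H_0\log\tau=\int H_0\log H_0+\log\int\tau^8\ge4L-C .$$
Hence $A\int G\tau\ge-\int G\triangle'\log\tau=\int(H_0-G)\log\tau\ge L/3$ for large $L$.
\end{proof}

Call a sequence of smooth functions $v$ \emph{controlled} if $|v|\le CL$ and $\int G|\triangle'v|\le CL$. By \eqref{eq:ly} and $\int|\triangle'G|\le2$, the function $\log G$ is controlled. So is $v=\log\tr'\gamma$ for $\gamma$ as in Theorem \ref{twy}(a), and in particular $\log\tau$. Indeed $|\triangle'v|\le\triangle'v+2A\tau$, and we can apply \eqref{eq:harm} and Lemma \ref{lem:G}.

\begin{lemma}\label{lem:level}
If $v$ is controlled and $\mathcal{I}$ is an interval, then $\int_{\{v\in\mathcal{I}\}}G|dv|^2\le C|\mathcal{I}|L$.
\end{lemma}

\begin{proof}
Choose $\phi$ so that $\phi''$ is the characteristic function of $\mathcal{I}$ and $0\le\phi'\le|\mathcal{I}|$. Then
$$\int G\phi''(v)|dv|^2=-\int\langle dG,d\phi(v)\rangle-\int G\phi'(v)\triangle'v .$$
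By \eqref{eq:harm} and the hypothesis, both terms are at most $C|\mathcal{I}|L$.
\end{proof}

Let $\gamma$ be any two-form uniformly bounded in $C^\infty$, and put $y_\gamma=\tr'\gamma/\tau$. This function is bounded. For a small uniform $\ve$, the function $\log(1+\ve y_\gamma)=\log\tr'(\Omega+\ve\gamma)-\log\tau$ is controlled. Lemma \ref{lem:level} therefore gives, for all $s>0$,
\begin{equation}\label{eq:y}
\int G|d\log\tau|^2\le CL^2,\qquad\int G|dy_\gamma|^2\le CL,\qquad\int_{\{|y_\gamma|\le s\}}G|dy_\gamma|^2\le CsL .
\end{equation}
For vector fields $V,W$ we have $\omega(V,W)=\tr'(\frac12\iota_W\iota_V\sigma)$. So \eqref{eq:y} applies to $\omega(V,W)/\tau$ when $V$ and $W$ are uniformly bounded in $C^\infty$.

We will cut $G$ off twice, keeping the following properties. A sequence of functions $w\ge0$, with $\sqrt w$ smooth, is \emph{admissible} if
\begin{enumerate}
\item[(i)] $\int w\tau\ge C^{-1}$ and $\int(w\tau+|d\sqrt w|^2)\le C$;
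\item[(ii)] $\int\langle dw,df\rangle\to0$ for every sequence of smooth functions $f$ with $\sup|f|$ and $\int w|df|^2$ bounded.
\end{enumerate}
The sequence $G/L$ is admissible by \eqref{eq:harm}, \eqref{eq:ly} and Lemma \ref{lem:G}. By (i), one-forms $\alpha$ satisfy
\begin{equation}\label{eq:dw}
\int|dw||\alpha|\le C\Big(\int w|\alpha|^2\Big)^{1/2}\le C\sup|\alpha|_g .
\end{equation}

\begin{lemma}\label{lem:cut}
Let $w$ be admissible and let $0\le\chi\le1$ be smooth functions with $\int w|d\chi|^2\to0$ and $\int\chi^2w\tau\ge C^{-1}$. Then $\chi^2w$ is admissible.
\end{lemma}

\begin{proof}
Property (i) is clear. If $\sup|f|$ and $\int\chi^2w|df|^2$ are bounded, then so is $\int w|d(\chi^2f)|^2$. We have
$$\int\langle d(\chi^2w),df\rangle=\int\langle dw,d(\chi^2f)\rangle-2\int\chi f\langle dw,d\chi\rangle+2\int\chi w\langle d\chi,df\rangle .$$
The three terms tend to zero by (ii), \eqref{eq:dw} and the Cauchy-Schwarz inequality respectively.
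\end{proof}

\begin{theorem}\label{thm:w1}
There are a uniform $\theta>0$ and an admissible sequence $w_1\le G/L$ such that
$$w_1\le L^{-1/2}\tau\quad\text{on }M,\qquad\tau\ge\Lambda^\theta\quad\text{on }\supp w_1 .$$
\end{theorem}

\begin{proof}
Serre's inequality \cite{Se1,Se2} states that a smooth compactly supported field $P$ of positive semidefinite symmetric matrices on $\mathbb{R}^4$ satisfies
$$\int(\det P)^{1/3}dx\le C\Big(\int|\operatorname{div}P|\,dx\Big)^{4/3},\qquad(\operatorname{div}P)^i=\sum_j\partial_jP^{ij}.$$
Let $f\ge0$ be supported in a chart in which $\sigma=\varrho\,dx$, and take $P^{ij}=f\varrho(g'^{ij}+\delta^{ij})$. Two eigenvalues of $(g'^{ij})$ are comparable to $\tau$, so $\det P\ge C^{-1}f^4\tau^2$. Since $\sum_j\partial_j(\varrho g'^{ij})=\varrho\triangle'x^i=O(\tau)$, the divergence of $P$ is $O(\sqrt\tau|df|+\tau f)$. Using a partition of unity, we obtain for all smooth $f\ge0$ on $M$
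\begin{equation}\label{eq:serre}
\Big(\int f^{4/3}\tau^{2/3}\Big)^{3/4}\le C\int(\sqrt\tau|df|+\tau f).
\end{equation}

Apply this to $f=\psi(\log G-a)^2G$, where $\psi\ge0$ is a fixed bump function equal to one on $[0,1]$. By \eqref{eq:ly}, $\int|d\sqrt f|^2\le C$, and then $\int f\tau\le C$ by Lemma \ref{lem:hardy}. So the right side of \eqref{eq:serre} is bounded, and for every $a$
$$\int_{\{a\le\log G\le a+1\}}\big(1+(G/\tau)^{1/3}\big)G\tau\le C .$$
Only $O(L)$ integers $a$ contribute. Summing over them, and using $\int_{\{G\le1\}}G\tau\le C$, we find
$$\int_{\{G\ge L^{1/4}\tau\}}G\tau\le CL^{11/12},\qquad\int_{\{G\le\Lambda^{3\theta}\}}G\tau\le C+C\theta L .$$
By Lemma \ref{lem:G}, for a small uniform $\theta$ the integral of $G\tau$ over $\{\Lambda^{3\theta}\le G\le L^{1/4}\tau\}$ is at least $C^{-1}L$.

Let $\phi$ increase smoothly from $0$ on $(-\infty,0]$ to $1$ on $[1,\infty)$, and put
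$$\chi=\phi\Big(\frac{\log G}{\theta L}-2\Big)\,\phi\Big(2+\frac{4\log(\tau/G)}{\log L}\Big).$$
Then $\chi=1$ on the set above, and $\Lambda^{2\theta}\le G\le L^{1/2}\tau$ on $\supp\chi$. Lemma \ref{lem:level}, applied to $\log G$ and $\log(\tau/G)$, gives $\int G|d\chi|^2\le CL/\log L$. By Lemma \ref{lem:cut} we may take $w_1=\chi^2G/L$.
\end{proof}

\section{Estimates from the torus action}

Let $X_1,X_2$ generate the action and put $Y_i=JX_i$. Since $J$ is invariant, $[X_i,X_j]=[X_i,Y_j]=0$. In this section we locate the direction in which $g'$ degenerates.

The form $\dot\omega_i=\mathcal{L}_{X_i}\omega$ is exact and of type $(1,1)$. Let $a_1,a_2$ be its eigenvalues with respect to $\omega$. Then $\int a_1a_2=\int_M\dot\omega_i^2=0$, while $a_1+a_2=\mathcal{L}_{X_i}\sigma/\sigma$ is bounded. Hence
\begin{equation}\label{eq:energy}
\int|\dot\omega_i|^2\le C,\qquad\int|X_i\log\tau|^2\le C\int(1+|\dot\omega_i|^2)\le C .
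\end{equation}
Put $h=\omega(X_1,X_2)$ and $y=h/\tau$. By Cartan's formula, $dh=\iota_{X_1}\dot\omega_2-\iota_{X_2}\dot\omega_1$. Since $|X_i|^2\le C\tau$, the one-form $\beta=dh/\tau$ satisfies
\begin{equation}\label{eq:beta}
\int w_1|\beta|^2\le L^{-1/2}\int\frac{|dh|^2}\tau\le CL^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:small}
We have $\int w_1\tau y^2\to0$.
\end{lemma}

\begin{proof}
Since $|y|\le C|X_1\wedge X_2|_g$, it suffices to work near a point where $X_1$ and $X_2$ are independent. Choose coordinates there on a product of closed discs $D\times D'$, with $X_1,X_2$ the coordinate fields of $D$. Let $\psi\ge0$ be a cutoff supported in the interior, and define a function on $D'$ by
$$n=\int_D\psi w_1y\,\omega=\int_D\psi w_1\tau y^2\,dx^1dx^2\ge0 .$$
We must show that $\int_{D'}n\to0$. Integration over $D$ commutes with $d$, the form $\omega$ is closed, and $|\alpha\wedge\omega|_g\le C\sqrt\tau|\alpha|$ for one-forms $\alpha$. So by (i) and \eqref{eq:y},
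$$\|\nabla n\|_{L^1(D')}\le C\int\sqrt\tau\,|d(\psi w_1y)|\le C .$$
The planar Sobolev inequality gives $\|n\|_{L^2(D')}\le C$.

Fix $R>0$. By \eqref{eq:basic} and \eqref{eq:energy}, outside a subset of $D'$ of area at most $C/R$ we have $\|\log\tau\|^2_{W^{1,2}(D)}\le R$. On such a slice, Trudinger's inequality gives $\int_D\tau^3\le C(R)$. By Theorem \ref{thm:w1}, $w_1\tau\le\Lambda^{-\theta}\tau^3$, so $n\le C(R)\Lambda^{-\theta}$ there. Thus $\limsup\int_{D'}n\le CR^{-1/2}$, and $R$ is arbitrary.
\end{proof}

\begin{lemma}\label{lem:w}
There is an admissible sequence $w\le w_1$ such that $\sup_{\supp w}|y|\to0$ and $\int w|dy|^2\to0$.
\end{lemma}

\begin{proof}
Fix $\ve>0$. Choose a smooth even function $\phi:\mathbb{R}\to[0,1]$ that vanishes near $0$, equals one for $|y|\ge\ve$, and satisfies $0\le y\phi'(y)\le\ve$. Since $dy=\beta-y\,d\log\tau$, integration by parts gives
$$\int w_1\frac{\phi'(y)}y|dy|^2=\int w_1\frac{\phi'(y)}y\langle dy,\beta\rangle+\int\phi(y)\langle dw_1,d\log\tau\rangle+\int w_1\phi(y)\triangle'\log\tau .$$
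The first term on the right tends to zero by \eqref{eq:y} and \eqref{eq:beta}. For the second, write
$$\phi(y)\,d\log\tau=\frac{\phi(y)}y\beta-d\Psi(y),\qquad\Psi'(y)=\frac{\phi(y)}y .$$
It then tends to zero by \eqref{eq:dw}, \eqref{eq:beta} and (ii). The third term is bounded independently of $\ve$, because $\log\tau$ is controlled. Since $\phi'^2\le\ve\phi'/y$, we conclude that
$$\limsup\int w_1|d\phi(y)|^2\le C\ve .$$
Also $\int\phi(y)w_1\tau\to0$ by Lemma \ref{lem:small}. Now let $\ve\to0$ sufficiently slowly along the sequence. By Lemma \ref{lem:cut}, $w=(1-\phi(y))^2w_1$ is admissible. We have $|y|\le\ve$ on its support, and $\int w|dy|^2\le C\ve$ by the last inequality in \eqref{eq:y}.
\end{proof}

We fix this sequence $w$ from now on. Let $M^\circ$ be the open set on which $X_1,X_2$ are linearly independent over $\mathbb{C}$ with respect to $J_\infty$. For $\ell=[\ell_1:\ell_2]\in\mathbb{RP}^1$ with $\ell_1^2+\ell_2^2=1$, put $X_\ell=\ell_1X_1+\ell_2X_2$, which is defined up to sign. Define
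$$E_{ij}=\omega(X_i,Y_j),\qquad m=\det E-h^2=\tfrac12\sigma(X_1,Y_1,X_2,Y_2).$$
The matrix $E$ is symmetric. Let $\ell(x)$ be the eigenline of its smaller eigenvalue. The next theorem says that $g'$ degenerates along $X_{\ell(x)}$, and that $\ell$ is nearly constant.

\begin{theorem}\label{thm:dir}
Let $K\subset M^\circ$ be compact. Far enough along the sequence, $\ell$ is smooth near $K\cap\supp w$, and $\int_Kw|d\ell|^2\to0$. Moreover, uniformly on $K\cap\supp w$, every two-form $\gamma$ satisfies
\begin{equation}\label{eq:dir}
\tr'\gamma=\frac{E_{11}+E_{22}}m\,\gamma(X_\ell,JX_\ell)+o(\tau)|\gamma|_g .
\end{equation}
\end{theorem}

\begin{proof}
On $K$ we have $m\ge C^{-1}$, and $E_{11}+E_{22}$ is comparable to $\tau$. Constants may now depend on $K$. By symmetry it is enough to work on the part of $K\cap\supp w$ where $E_{22}\ge E_{11}$. Put
$$\lambda=E_{22},\qquad p=\frac{E_{12}}\lambda,\qquad q=\frac h\lambda,\qquad U=X_1-pX_2+qY_2,\qquad V=JU=Y_1-pY_2-qX_2 .$$
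Then $\lambda$ is comparable to $\tau$, $|p|\le1$, $q\to0$ uniformly, and $E_{11}=(p^2+q^2)\lambda+m/\lambda$. The frame $U,V,X_2,Y_2$ is $g'$-orthogonal, with $|U|^2=|V|^2=m/\lambda$ and $|X_2|^2=|Y_2|^2=\lambda$. Therefore
$$\tr'\gamma=\frac\lambda m\gamma(U,V)+\frac1\lambda\gamma(X_2,Y_2).$$
The line $\ell$ is a smooth function of $p$ and the small quantity $q^2+m/\lambda^2$, and equals $[1:-p]$ when the latter vanishes. This proves \eqref{eq:dir}.

By \eqref{eq:y}, $\int w|d(\lambda/\tau)|^2\le C$, and so $\int w|d\log\lambda|^2\le CL$ on our region. Since $q=y\tau/\lambda$ and $\tau\ge\Lambda^\theta$, Lemma \ref{lem:w} shows that on this region
\begin{equation}\label{eq:errors}
\int w\Big(|dq|^2+q^2\lambda+\frac{|d\log\lambda|^2}{\lambda^2}+\frac1\lambda\Big)\to0 .
\end{equation}
This handles the derivative of $q^2+m/\lambda^2$, so it remains to estimate $dp$.

Let $W=[Y_1,Y_2]$. Evaluating $d\omega=0$ on $(X_1,X_2,Y_j)$ and $(X_j,Y_1,Y_2)$ gives
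$$X_1E_{2j}-X_2E_{1j}+Y_jh=0,\qquad X_jh-Y_1E_{j2}+Y_2E_{j1}=\omega(W,X_j).$$
For $j=2$ these equations read
\begin{align*}
X_2p-Y_2q&=U\log\lambda,\\
Y_2p+X_2q&=V\log\lambda+\lambda^{-1}\omega(W,X_2).
\end{align*}
Using them to eliminate $U\lambda$ and $V\lambda$ from the equations for $j=1$, we find
\begin{align*}
\lambda(Up+Vq)&=X_2(m/\lambda)+q\,\omega(W,X_2),\\
\lambda(Uq-Vp)&=-Y_2(m/\lambda)+\omega(W,U)-q\,\omega(W,Y_2).
\end{align*}
These four equations determine $dp$ in our orthogonal frame. Since $|W|\le C\sqrt\lambda$, they give
$$|dp|\le C\Big(|dq|+|q|\sqrt\lambda+\frac{|d\log\lambda|}\lambda+\frac1{\sqrt\lambda}\Big).$$
By \eqref{eq:errors}, $\int w|dp|^2\to0$ on our region, as required.
\end{proof}

\section{Convergence of the currents}

We now pass to the limit and reach a contradiction. By (i), we may assume that
$$S(\gamma)=\lim\int w\tr'\gamma$$
exists for every continuous two-form $\gamma$. The current $S$ is nonzero and positive. That is, $S(\gamma)=\int\gamma(\vec S)\,d\mu$, where $\mu=\lim w\tau\sigma$ and $\vec S$ is almost everywhere a convex combination of bivectors $v\wedge J_\infty v$ with $|v|_{g_\infty}=1$. By (ii), $S(dd^cF)=0$ for all smooth $F$, with $d^c$ taken for $J_\infty$. We will also use
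\begin{equation}\label{eq:wu}
\int w\le C\Lambda^{-\theta}\to0,\qquad\int w|du|^2\le C,
\end{equation}
where the second bound comes from Lemma \ref{lem:hardy}.

Let $M'\supset M^\circ$ be the set on which $X_1,X_2$ are linearly independent over $\mathbb{R}$. For $\ell'\ne\ell$ the fields $X_\ell$, $J_\infty X_\ell$ and $X_{\ell'}$ commute pairwise. The set $M^\circ$ is where all three are independent, and $M'$ is where $X_\ell,X_{\ell'}$ are independent. Hence both sets are preserved by the flows of $X_\ell$ and $J_\infty X_\ell$.

\begin{lemma}\label{lem:liouville}
Let $O$ be $M^\circ$ or $M'$. Suppose we are given maps $x\mapsto\ell(x)\in\mathbb{RP}^1$ which, for each compact $K\subset O$, are eventually smooth near $K\cap\supp w$ and satisfy $\int_Kw|d\ell|^2\to0$. For a form $\gamma$ on $M$ depending on a parameter $\ell$, write $\hat\gamma(x)=\gamma(x,\ell(x))$. Suppose that $\nu$ is a positive Radon measure on $O\times\mathbb{RP}^1$ with
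\begin{equation}\label{eq:nu}
\int w\tr'\hat\gamma\to\int\gamma(X_\ell,J_\infty X_\ell)\,d\nu
\end{equation}
for all continuous families of two-forms compactly supported in $O\times\mathbb{RP}^1$. Then $\nu=0$.
\end{lemma}

\begin{proof}
Fix an open arc $\mathcal{A}\subset\mathbb{RP}^1$ and a smooth choice of the sign of $X_\ell$ over it. The fields $X=X_\ell$ and $Y=J_\infty X_\ell$ generate an action $\Phi_z$ of $\mathbb{C}$ on $O\times\mathcal{A}$. All test objects below have compact support in $O\times\mathcal{A}$, and $d$, $d^c$ act on them in the variable $x$ only. Only the values of their hatted versions near $\supp w$ matter, and we extend these smoothly to $M$ with the same bounds.

For a smooth family of one-forms $\alpha$, the hypothesis on $d\ell$ and \eqref{eq:nu} give
\begin{equation}\label{eq:flux}
\int\tr'(dw\wedge\hat\alpha)=-\int w\tr' d\hat\alpha\to-\int\big(X(\alpha(Y))-Y(\alpha(X))\big)d\nu .
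\end{equation}
For a smooth function $F$, the forms $d^c\hat F$ and $\widehat{d^cF}$ differ by a term tending to zero in $L^2(w\sigma)$. Taking $\alpha=d^cF$ and using (ii) and \eqref{eq:dw}, we get $\int(X^2+Y^2)F\,d\nu=0$. So for $F\ge0$, the function $z\mapsto\int F\circ\Phi_z\,d\nu$ is harmonic and nonnegative on $\mathbb{C}$. By Liouville's theorem it is constant, which means that $\nu$ is $\Phi$-invariant. The right side of \eqref{eq:flux} therefore vanishes:
\begin{equation}\label{eq:closed}
\int\tr'(dw\wedge\hat\alpha)\to0 .
\end{equation}
By \eqref{eq:dw}, this remains true for uniformly convergent sequences of continuous families with a common compact support, such as $Fb$ and $u\,d^cF$.

Now multiply \eqref{eq:lapu} by $w\hat F$ and integrate. By \eqref{eq:closed},
$$\int w\hat F\tr' db=-\int\tr'(dw\wedge\hat Fb)-\int w\tr'(d\hat F\wedge b)\to-\int(dF\wedge b_\infty)(X,Y)\,d\nu .$$
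For the Laplacian term, write
$$\int w\hat F\triangle'u=-\int\langle dw,d(\hat Fu)\rangle+\int u\langle dw,d\hat F\rangle-\int w\langle du,d\hat F\rangle .$$
The first term tends to zero by (ii) and \eqref{eq:wu}, and the second by \eqref{eq:closed}. With $\alpha=d^cF$, the third equals
$$-\int w\tr'(du\wedge\hat\alpha)+o(1)=\int u\tr'(dw\wedge\hat\alpha)+\int uw\tr' d\hat\alpha+o(1),$$
which tends to $\int u_\infty(X^2+Y^2)F\,d\nu$. Since $\int w\to0$, we arrive at
\begin{equation}\label{eq:null}
\int\Big(F\,\Omega_\infty(X,Y)+u_\infty(X^2+Y^2)F-(dF\wedge b_\infty)(X,Y)\Big)d\nu=0 .
\end{equation}

Take $F=\int_{\mathbb{C}}\psi(z)F_0\circ\Phi_{-z}\,dV_0(z)$, where $\psi\in C_c^\infty(\mathbb{C})$ and $F_0$ is an arbitrary test function. By the invariance of $\nu$, \eqref{eq:null} says that the orbit $f:\mathbb{C}\to M$ of any point of $\supp\nu$ satisfies
$$\int_{\mathbb{C}}\psi\,f^*\Omega_\infty=-\int_{\mathbb{C}}(u_\infty\circ f)\Delta_0\psi\,dV_0+\int_{\mathbb{C}}d\psi\wedge f^*b_\infty .$$
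Choose $\psi=\chi^2$ with $\chi=\phi(\log|z|/\log R)$, where $\phi=1$ on $(-\infty,1]$ and $\phi=0$ on $[2,\infty)$. The Euclidean integrals of $|\Delta_0\psi|$ and $|\nabla\chi|^2$ are at most $C/\log R$. As $u_\infty$ and $b_\infty$ are bounded and $f$ is $J_\infty$-holomorphic, the area $a_R=\int\chi^2f^*\Omega_\infty$ satisfies
$$a_R\le\frac C{\log R}+C\Big(\frac{a_R}{\log R}\Big)^{1/2}.$$
Letting $R\to\infty$ shows that $f$ is constant. But $X$ has no zeros on $O$. So $\nu$ vanishes on $O\times\mathcal{A}$, and the arc $\mathcal{A}$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First take $O=M^\circ$ and $\ell$ as in Theorem \ref{thm:dir}. Let $\nu$ be a limit of the images of the measures $m^{-1}(E_{11}+E_{22})w\sigma$ under $x\mapsto(x,\ell(x))$. Then \eqref{eq:dir} gives \eqref{eq:nu}, so $\nu=0$. Hence $\mu(M^\circ)=0$.

Next take $O=M'$. Since $\int w|h|\to0$, we have $\sigma_\infty(X_1\wedge X_2\wedge\vec S)=0$ almost everywhere. On $M'\setminus M^\circ$, the bivector $X_1\wedge X_2$ is a nonzero multiple of $X_1\wedge J_\infty X_1$. Positivity then forces
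$$\vec S=\frac{X_1\wedge J_\infty X_1}{|X_1|^2_{g_\infty}}$$
almost everywhere on $M'$. Thus \eqref{eq:nu} holds with the constant map $\ell=[1:0]$ and the measure $|X_1|_{g_\infty}^{-2}\mu$. It follows that $\mu(M')=0$.

So $S$ is supported on $M\setminus M'$. The action has finitely many isotropy groups, so this set is the union of the fixed sets of finitely many circles. It consists of finitely many points and closed embedded connected $J_\infty$-holomorphic curves $\Sigma_i$. Let $Z$ be the finite set of isolated points and intersection points.

Let $N$ be a point of $Z$ or one of the curves, and let $d_N$ be the distance to $N$. Apply $S(dd^cF)=0$ to $F=\ve^2\phi(d_N^2/\ve^2)$, where $\phi$ has compact support and $\phi(s)=s$ near $0$. As $\ve\to0$, dominated convergence gives
$$\int_N(dd^cd_N^2)(\vec S)\,d\mu=0 .$$
Along $N$, the form $dd^cd_N^2$ is nonnegative on complex lines and vanishes only on those tangent to $N$. Hence $\mu(Z)=0$ and $S=\sum\rho_i[\Sigma_i]$ for nonnegative distributions $\rho_i$. Using $S(dd^cF)=0$ again, $\rho_i$ is harmonic on $\Sigma_i\setminus Z$. A nonnegative harmonic function on a compact Riemann surface with finitely many punctures is constant. Therefore $S$ is closed.

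This means that $\int\tr'(dw\wedge\alpha)\to0$ for every smooth one-form $\alpha$. By \eqref{eq:dw} and the uniform convergence of $b$, we get $\int w\tr' db\to0$. By (ii) and \eqref{eq:wu}, $\int w\triangle'u\to0$ and $\int w\to0$. Now \eqref{eq:lapu} gives $\int w\tau\to0$, contradicting (i).
\end{proof}

Finally we deduce existence by the continuity method, as in \cite{D,W}.

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\mathcal{Z}$ be the space of closed $J$-anti-invariant two-forms. For any compatible symplectic form $\omega$, the space $\mathbb{R}\omega\oplus\mathcal{Z}$ consists of self-dual harmonic forms for its metric. We claim that $\dim\mathcal{Z}=b^+-1$, so that it contains all of them. This is automatic in case (b). In case (a), harmonic forms for $g$ are left invariant by Nomizu's theorem \cite{N}. So a self-dual harmonic form that is $L^2$-orthogonal to $\Omega$ is pointwise orthogonal to it, and lies in $\mathcal{Z}$. In case (a) the center of $\mathrm{Nil}^3\times\mathbb{R}$ also induces a free action of $T^2$ preserving $J$.

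Consider \eqref{eq:cy} with volume form $(1-t)\Omega^2+t\sigma$, for $0\le t\le1$. The set of $t$ for which it is solvable contains $0$, and is closed by Theorem \ref{main}. For openness, let $\omega$ be a solution and consider, on H\"older spaces of one-forms, the map
$$\alpha\mapsto\big((\omega+d\alpha)^2,(d\alpha)^a\big).$$
It takes values in the pairs $(\sigma',\gamma)$ with $\int_M\sigma'=\int_M\Omega^2$, $\gamma$ anti-invariant, and $\int_M\gamma\wedge\xi=0$ for all $\xi\in\mathcal{Z}$. Its derivative at $0$ is identified with $d^+$, whose cokernel is $\mathbb{R}\omega\oplus\mathcal{Z}$. So the derivative is surjective, and the implicit function theorem applies. In the gauge $d^*\alpha=0$ the system is elliptic, so the solutions are smooth.

Uniqueness is due to Donaldson \cite{D}. Two solutions satisfy $(\omega_1-\omega_2)^2\le0$ pointwise, with equality only where they agree, and this form has integral zero.
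\end{proof}

\end{document}
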